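# The Furstenberg set conjecture in ℝ³ for 2s ≤ t ≤ 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the three-dimensional Furstenberg set conjecture of Wang and Wu in the range $0<2s\le t\le 1$, with the sharp exponent $t+2s$. No stickiness, spacing or regularity is assumed. In particular, if $0<s\le 1/2$ and $E\subset\mathbb R^3$ contains an $s$-dimensional subset of a line in every direction, then $\dim_H E\ge 1+2s$. The only deep input is the planar Furstenberg theorem of Ren and Wang.

## 1. Introduction

A *$\delta$-tube* is the $\delta$-neighbourhood of a unit segment in $B(0,2)\subset\mathbb R^3$. Write $|Y|_\delta$ for the $\delta$-covering number of $Y$. A nonempty set $Y$ is a *$(\delta,s,C)$-set* if $|Y\cap B(x,r)|_\delta\le Cr^s|Y|_\delta$ for all $x$ and all $r\in[\delta,1]$. A finite nonempty family $\mathbb T$ of tubes satisfies the *$t$-Frostman convex Wolff axiom with error $C$* if
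$$\#\{T\in\mathbb T:T\subset \Pi\}\le C|\Pi|^t\,\#\mathbb T\qquad\text{for every convex set }\Pi.$$

**Conjecture** (Wang–Wu [WW]). *Let $0<s\le1$, $0<t<2$ and $\varepsilon>0$. There is $\eta>0$ such that the following holds for small $\delta$. If $\mathbb T$ satisfies the $t$-Frostman convex Wolff axiom with error $\delta^{-\eta}$, and each $Y(T)\subset T$ is a $(\delta,s,\delta^{-\eta})$-set, then*
$$\Big|\bigcup_{T\in\mathbb T} Y(T)\Big|_\delta\ge\delta^{-\min\{s+2t,\;t+2s,\;2+s\}+\varepsilon}.$$

We prove the following.

**Theorem 1.** *Let $0<2s\le t\le1$ and $\varepsilon>0$. There are $\eta,\delta_0>0$ such that the following holds for $\delta<\delta_0$. If $\mathbb T$ satisfies the $t$-Frostman convex Wolff axiom with error $\delta^{-\eta}$, and each $Y(T)\subset T$ is a $(\delta,s,\delta^{-\eta})$-set, then*
$$\Big|\bigcup_{T\in\mathbb T} Y(T)\Big|_\delta\ \ge\ \delta^{-t-s+\varepsilon}\,\min_{T\in\mathbb T}|Y(T)|_\delta .$$

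Since $|Y(T)|_\delta\ge\delta^{\eta-s}$, this proves the conjecture for $0<2s\le t\le1$.

**Corollary 2.** *Let $0<s\le 1$ and $E\subset\mathbb R^3$. Suppose that in every direction there is a line $\ell$ with $\dim_H(E\cap\ell)\ge s$. Then*
$$\dim_H E\ge 1+2s\quad\text{if } s\le\tfrac12,\qquad\qquad \dim_H E\ge\tfrac32+s\quad\text{if } s\ge\tfrac12 .$$

**Sharpness.** The standard lattice example shows that $t+2s$ is optimal. Take the lines $\tau\mapsto(\tau,a+\tau v)$ with $a,v\in(R^{-1}\mathbb Z\cap[0,1])^2$ and $R\sim\delta^{-t/2}$. Shade them at the rationals $\tau\in[0,\frac12]$ with denominator at most $\delta^{-s/2}$. These times form a $(\delta,s,O(1))$-set, and there are $O(\delta^{-t-2s})$ shaded points in all. A rectangle with sides $\alpha,\beta\in[\delta,1]$ contains a proportion $\lesssim(\alpha+R^{-1})(\beta+R^{-1})\lesssim(\alpha\beta)^{t/2}$ of the lattice points. Applying this to $a$ and $v$ gives the convex Wolff axiom.

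### Previous results

The planar Furstenberg conjecture was proved by Ren and Wang [RW], building on Orponen and Shmerkin [OS].

In $\mathbb R^3$, the case $s=t=1$ is the Kakeya theorem of Wang and Zahl [WZ]. Craig [Cr], whose paper is our starting point, reduced the quasi-Assouad version of the case $s=1$, $t\le 1$ to sticky sets. The exponent $t+2s$ is the continuous analogue of the Guth–Katz incidence theorem [GK]. Guth, Solomon and Wang [GSW] proved the corresponding incidence bound for well-spaced tubes. For general families of tubes I know of no previously established case with $s<t<2-s$, the range where $t+2s$ is the unique minimum.

For lines in every direction, the conjectured exponent $1+2s$ goes back to Zhang [Z]. The best earlier bounds known to me are:

- $1+s$, which is elementary;
- $\frac34+\frac74s$, from the two-ends hairbrush inequality of [WW];
- $3s$, from the Kakeya maximal conjecture in $\mathbb R^3$, a proof of which was announced by OpenAI in October 2026 (see [R]).

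At $s=\frac12$ the best of these is $13/8$, while Corollary 2 gives $2$. Corollary 2 improves on all three for $0<s<\frac34$.

Cohen [Co] disproved the related two-ends conjecture of Wang and Wu in $\mathbb R^3$. The recent sharp estimates of [CSWZ] require non-concentration at almost every scale, which excludes the lattice example.

We do not prove the conjecture when $s>t/2$ or $t>1$.

### Idea of the proof

Let $X$ be a typical shaded point of a typical line $\ell$. We must show that $X$ carries at least $t+s$ units of information about $\ell$.

We choose two coordinates transverse to the time axis and read their binary digits in short alternating blocks. Each coordinate then behaves like a planar problem. The theorem of Ren and Wang, together with an additive inequality in the style of Mann, shows that each coordinate contributes its share of the multiplicity plus $s$ per unit of scale. This gain starts at the first scale where that coordinate has any multiplicity.

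The scales before that need a separate argument. Take a second line through $X$, and adapt the coordinates to the plane spanned by the two lines. For the coordinate inside this plane, the second line supplies the gain. For the normal coordinate there are two cases. If the plane is constant along $\ell$, the convex Wolff axiom lets us rescale it away. If the plane turns along $\ell$, a hairbrush argument supplies the gain. Only this last step uses $2s\le t$.

## 2. Tools

### 2.1 Information

We use Kolmogorov complexity as bookkeeping, as Lutz and Stull [LS] did for planar Furstenberg sets. It replaces all pigeonholing.

Fix a nonprincipal ultrafilter on $\mathbb N$; all limits and $o(1)$ terms in the sequence index refer to it. Fix a sequence of integers $n\to\infty$ and put $\delta=2^{-n}$. Fix also a sequence of finite strings, the *background*. A *datum* is a sequence of tuples of rationals of total bit length $O(n)$. We suppress the sequence index, and write $x\lessapprox y$ for $x\le\delta^{-o(1)}y$.

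For data $\alpha,\beta,\gamma$ define
$$H(\alpha\mid\beta)=\lim \frac{K(\alpha\mid\beta)}{n},\qquad I(\alpha:\beta\mid\gamma)=H(\alpha\mid\gamma)-H(\alpha\mid\beta,\gamma),$$
where $K$ is prefix complexity conditional on the background. By symmetry of information [LV],
$$H(\alpha,\beta\mid\gamma)=H(\alpha\mid\gamma)+H(\beta\mid\alpha,\gamma).$$
So $I$ is symmetric and nonnegative, and the usual rules for Shannon entropy apply. We say that $\beta$ *determines* $\alpha$ if $H(\alpha\mid\beta)=0$. Any datum can be added to the background, so every statement below also holds conditionally.

For $|\alpha|\lessapprox1$ and $r\ge0$, let $[\alpha]_r$ be $\alpha$ rounded down, in each coordinate, to a multiple of $2^{-\lfloor rn\rfloor}$. In formulas defining data, $\delta^r$ means $2^{-\lfloor rn\rfloor}$. Any approximation to $\alpha$ with error $\lessapprox\delta^r$ determines $[\alpha]_r$. For scalar $\alpha$, the function $r\mapsto H([\alpha]_r\mid\beta)$ is nondecreasing, $1$-Lipschitz, and zero at $r=0$.

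An *expression* is a function built from coordinates by arithmetic, rounding and forming tuples. The next lemma is the typization argument of [HRSV].

**Lemma 3 (copies).** *Given data $\alpha,\beta,\gamma$, there is a datum $\alpha'$ such that $I(\alpha':\gamma\mid\beta)=0$ and*
$$H(f(\alpha',\beta))=H(f(\alpha,\beta))\quad\text{for every expression } f.$$
*We may also require $(\alpha',\beta)$ to satisfy any finite list of equalities and inequalities between expressions and powers of $2$ that $(\alpha,\beta)$ satisfies.*

We call $\alpha'$ a *copy of $\alpha$ over $\beta$, independent of $\gamma$*. We always require copies to obey the same size bounds as the originals. By the chain rule, conditional quantities are preserved too.

*Proof.* By Lipschitz continuity in the rounding exponents, it suffices to treat countably many expressions $f_1,f_2,\dots$. Fix $R$. Let $\mathcal A$ be the set of $\alpha'$, no longer than $\alpha$, that satisfy the prescribed relations and for which
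$$K(\alpha'\mid\beta),\qquad K(f_j(\alpha',\beta)),\qquad K(\alpha',\beta\mid f_j(\alpha',\beta))\qquad(j\le R)$$
are at most their values at $\alpha$.

This set contains $\alpha$ and can be enumerated from $\beta$ and $O_R(\log n)$ further bits. Hence $\log_2\#\mathcal A\ge K(\alpha\mid\beta)-O_R(\log n)$. By counting, some $\alpha'\in\mathcal A$ has $K(\alpha'\mid\beta,\gamma)\ge\log_2\#\mathcal A-1$.

Up to $O_R(\log n)$, this gives the independence and the equality $K(\alpha',\beta)=K(\alpha,\beta)$. The chain rule then forces equality in both bounds involving $f_j$. Let $R\to\infty$ slowly. ∎

Independent copies are separated. Precisely, suppose that $\gamma$ includes $\alpha$, and put $\xi=f(\alpha,\beta)$ and $\xi'=f(\alpha',\beta)$. Then
$$H([\xi]_r\mid\beta)>0\ \text{ for all } r>0\quad\Longrightarrow\quad|\xi-\xi'|\gtrapprox1.\tag{2.1}$$
Indeed, if $|\xi-\xi'|\le\delta^r$, then $H([\xi]_r\mid\beta)=H([\xi']_r\mid\beta)=H([\xi']_r\mid\beta,\gamma)=0$.

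### 2.2 The planar input

We use the following theorem. A dyadic tube is the union of the lines whose slope and intercept lie in a given dyadic $\delta$-square, and it is identified with that square.

**Theorem** (Ren–Wang [RW, Theorem 4.1]). *Let $\sigma\in(0,1]$, $u\in(0,2]$ and $\varepsilon>0$. There is $\eta>0$ such that the following holds for small dyadic $\delta$. Let $\mathcal P$ be a $(\delta,u,\delta^{-\eta})$-set of dyadic $\delta$-squares in $[0,1)^2$. For each $p\in\mathcal P$, let $\mathcal T(p)$ be a $(\delta,\sigma,\delta^{-\eta})$-set of $\sim M$ dyadic tubes meeting $p$. Then*
$$\#\bigcup_p\mathcal T(p)\gtrsim_\varepsilon \delta^{-\min\{u,(u+\sigma)/2,1\}+\varepsilon}M .$$

**Lemma 4.** *Let $k>0$ and $\sigma,b\in(0,1]$. Let $a,v,\tau$ be scalar data with $|a|,|v|\lessapprox1$ and $\tau\in[0,1]$. Suppose $\Lambda$ determines $[(a,v)]_k$, $Z$ determines $[(\tau,a+\tau v)]_k$, and*
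$$H([\tau]_r\mid\Lambda)\ge\sigma r,\qquad H([v]_r\mid Z)\ge br\qquad(0\le r\le k).$$
*Then $I(Z:\Lambda)\ge k\min\{1,b+\sigma\}$.*

*Proof.* Subtracting integer parts, we may assume $a,v\in[0,1)$. Put $\Lambda_r=[(a,v)]_r$, $Z_r=[(\tau,a+\tau v)]_r$, and
$$\kappa=\inf_{0<r\le k}I(Z_r:\Lambda_r)/r,\qquad u=\kappa+b.$$
For $r\le k$ we have $H(\Lambda_r)=I(Z_r:\Lambda_r)+H(\Lambda_r\mid Z_r)\ge ur$. In particular $u\le2$. We claim that
$$I(Z_r:\Lambda_r)\ge r\min\{u,(u+\sigma)/2,1\}\qquad(0<r\le k).\tag{2.2}$$

Fix $r$. Let $\mathcal A$ be the set of line–time pairs on the $\delta^r$-grid for which the quantities
$$K(\Lambda_r),\qquad K(Z_r),\qquad K(\Lambda_r\mid\Lambda_\rho),\qquad K([\tau]_r\mid[\tau]_\rho,\Lambda_r)$$
are at most their values for our pair. Here $\rho$ runs over a finite mesh of $[0,r]$, refined slowly as $n\to\infty$.

As in Lemma 3, $\#\mathcal A\gtrapprox\delta^{-H(\Lambda_r,[\tau]_r)}$. At most $\lessapprox\delta^{-H(\Lambda_r)}$ lines occur in $\mathcal A$, and each occurs with $\lessapprox M:=\delta^{-H([\tau]_r\mid\Lambda_r)}$ times. Hence $\gtrapprox\delta^{-H(\Lambda_r)}$ of the lines have $\gtrapprox M$ times. Keep these lines, with equally many times on each.

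The bounds on $K(\Lambda_r\mid\Lambda_\rho)$ show that these lines form a $(\delta^r,u,\delta^{-o(1)})$-set. The last bounds show that the times on each line form a $(\delta^r,\sigma,\delta^{-o(1)})$-set. The number of points that occur is $\lessapprox\delta^{-H(Z_r)}$. After point–line duality, the Ren–Wang theorem gives (2.2).

Thus $\kappa\ge\min\{\kappa+b,(\kappa+b+\sigma)/2,1\}$, which forces $\kappa\ge\min\{1,b+\sigma\}$. Finally, $I(Z:\Lambda)\ge I(Z_k:\Lambda_k)\ge\kappa k$. ∎

### 2.3 An additive lemma

This is a weighted variant of an inequality of Mann [M] for sumsets.

**Lemma 5.** *Let $A,B,\sigma:\{0,\dots,R-1\}\to[0,1]$ satisfy $B(0)>0$ and $\sum_{x<p}\sigma(x)\ge sp$ for $0\le p\le R$. Whenever $B(j)>0$ and $\sigma(x)>0$, suppose that*
$$A(i)\ge\min\{1,B(j)+\sigma(x)\}\qquad\text{for } i\in\{j+x,\ j+x+1\},\ i<R.$$
*Then for some $p\in\{0,\dots,R\}$,*
$$\sum_{i<R}A(i)\ \ge\ \sum_{i<p}B(i)+sp+(R-p).$$

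*Proof.* We show by induction on $p$ that
$$\sum_{i<p}(A(i)-B(i))\ge sp\qquad\text{whenever } p=0\text{ or }A(p-1)<1.$$
The lemma follows by taking the least $p$ such that $A=1$ on $[p,R)$.

Suppose $A(p-1)<1$. Then
$$B(i)\le 1-\sigma(p-1-i)\qquad(i<p).\tag{2.3}$$
Let $j<p$ be the largest index with $B(j)>0$. Put $j_1=j$ if $A(j)<1$, and $j_1=j+1$ otherwise. In both cases $j_1<p$, and the hypothesis gives
$$A(i)-B(i)\ge\sigma(i-j_1)\qquad(j_1\le i<p).$$
Let $j_0\le j_1$ be least such that $A=1$ on $[j_0,j_1)$. On this interval (2.3) gives $A(i)-B(i)\ge\sigma(p-1-i)$. Adding the two bounds,
$$\sum_{j_0\le i<p}(A(i)-B(i))\ge\sum_{x<p-j_0}\sigma(x)\ge s(p-j_0).$$
Since $j_0=0$ or $A(j_0-1)<1$, the induction closes. ∎

## 3. Reduction to a key proposition

A *line* is a datum $\ell=(a,v)\in\mathbb Q^2\times\mathbb Q^2$ of size $\lessapprox1$. We regard it as the graph of $\ell(\tau)=a+\tau v$, and call $\tau$ the time and $v$ the velocity. Superscripts $y,z$ denote the two coordinates of $\mathbb R^2$.

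**Proposition 6.** *Let $0<s\le b\le1-s$ and $0\le L_1\le L_2\le1$, with $L_2>0$. Let $\ell=(a,v)$ be a line, let $\tau\in[0,1]$ be a datum, and put*
$$X=\big(\tau,\ [\ell^z(\tau)]_{L_1},\ [\ell^y(\tau)]_{L_2}\big).$$
*Assume:*

- **(H1)** *$H([\tau]_r\mid\ell)\ge sr$ for $0\le r\le1$.*
- **(H2)** *$H([v]_r\mid X)\ge br$ for $0\le r\le L_2$, and $H([v^y]_r\mid X)>0$ for all $r>0$.*
- **(H3)** *If $L_1>0$, there are no $r>0$ and scalar datum $|\omega|\lessapprox1$ such that $[(\omega,\,v^z-\omega v^y)]_r$ is determined by $X$ and also by $\ell$.*

*Then $I(X:\ell)\ge s(L_1+L_2)+bL_1$.*

Hypothesis (H3) says that the lines through $X$ do not lie in a plane that is constant along $\ell$.

### Proof of Theorem 1, assuming Proposition 6

**A typical incidence.** Suppose the theorem fails for some $\varepsilon$. Then there is a sequence of counterexamples with $\delta\to0$ and errors $\delta^{-o(1)}$. Let $M=\min_T|Y(T)|_\delta$.

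At the cost of constant factors, we may assume that $\delta=2^{-n}$, and that each tube lies within $O(\delta)$ of the graph over $[0,1]$ of a bounded line on the $\delta$-grid. (Keep a third of the tubes, permute the axes, and rescale.) The grid times of $Y(T)$ form a $(\delta,s,\delta^{-o(1)})$-set with $\gtrsim M$ elements.

Choose $T$ uniformly, with line $\ell$. Then choose one of its times $\tau$ uniformly, and put $X=(\tau,[\ell(\tau)]_1)$. Take as background the list of all possible values of $X$. Then
$$H(X)\le t+s-\varepsilon+\lim n^{-1}\log_2M.$$

Kraft's inequality $\sum2^{-K}\le1$ and a union bound show that, for a suitable $\zeta=o(1)$, the following hold together with positive probability:

- $K(\Pi)\ge t\log_2(1/|\Pi|)-\zeta n$ for every rational convex polytope $\Pi\supset T$;
- $K([\tau]_{j/n}\mid\ell)\ge sj-\zeta n$ for $0\le j\le n$;
- $K(\tau\mid\ell)\ge\log_2M-\zeta n$.

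For example, the first fails with probability at most $\delta^{-o(1)}\sum_\Pi2^{-K(\Pi)-\zeta n}$. Fix such a choice. Then (H1) holds. Since $H(X)=I(X:\ell)+H(\tau\mid\ell)$, we reach a contradiction once we prove
$$I(X:\ell)\ge t+s.\tag{3.1}$$

**Choice of angle.** Put $b=t-s$, so that $s\le b\le1-s$. Let $q\in[0,1]$ minimize $H([v]_q\mid X)-bq$. Then
$$H([v]_q\mid X)\le bq,\qquad H([v]_{q+r}\mid X,[v]_q)\ge br\quad(0\le r\le1-q).\tag{3.2}$$
If $q<1$, then after possibly exchanging $y$ and $z$ we also have $H([v^y]_{q+r}\mid X,[v]_q)>0$ for all $r>0$.

**Choice of plank.** Let $0\le\theta\le1-q$, and let $w=[w]_\theta$ be a scalar datum with $|w|\lessapprox1$. Call $(\theta,w)$ *admissible* if
$$D=\big(w,\ [\ell]_q,\ [\ell^z-w\ell^y]_{q+\theta}\big)$$
is determined by $\ell$ and also by $(X,[v]_q)$. The pair $(0,0)$ is admissible.

The supremum of the admissible $\theta$ is attained. To see this, take admissible pairs $(\theta_j,w_j)$ with $\theta_j$ increasing to the supremum. For each $j$, on a set of indices in the ultrafilter, both conditional complexities are at most $n/j$ and $|w_j|\le2^{n/j}$. At the $i$-th index use the largest $j\le i$ for which this holds. This gives an admissible pair with maximal $\theta$, which we fix.

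The datum $D$ determines a polytope of volume $\lessapprox\delta^{2q+\theta}$ containing $T$. Also $H(D\mid X)\le bq$ by (3.2). Since $\ell$ determines $D$,
$$I(X:\ell)=I(X:D)+I(X:\ell\mid D)\ge t(2q+\theta)-bq+I(X:\ell\mid D).\tag{3.3}$$
If $q=1$, this is already (3.1).

**Rescaling.** If $q<1$, add $D$ to the background and replace the coordinates of $\ell$ by
$$\delta^{-q}\big(\ell^y-[\ell^y]_q\big)\qquad\text{and}\qquad\delta^{-q-\theta}\big(\ell^z-w\ell^y-[\ell^z-w\ell^y]_{q+\theta}\big).$$
Then $X$ is equivalent to the datum in Proposition 6 with $L_2=1-q$ and $L_1=1-q-\theta$. Hypothesis (H1) persists because $\ell$ determines $D$. Hypothesis (H2) follows from (3.2) and the choice of $y$, because $(X,D)$ and $(X,[v]_q)$ determine each other.

Suppose (H3) failed for some $\omega$ and $r$. We may assume $r\le L_1$. Then $X$ would also determine the intercept $[a^z-\omega a^y]_r$ of the rescaled line. So $(\theta+r,\ [w+\delta^\theta\omega]_{\theta+r})$ would be admissible, contradicting maximality.

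Proposition 6 now gives $I(X:\ell\mid D)\ge tL_1+sL_2$. By (3.3),
$$I(X:\ell)\ge t(2q+\theta)-(t-s)q+t(1-q-\theta)+s(1-q)=t+s.\qquad∎$$

## 4. Proof of Proposition 6

### Step 1. A second line, and a plane that turns

Let $\ell'=(a',v')$ be a copy of $\ell$ over $X$, independent of $\ell$, which gives the same point $X$ at time $\tau$. By (H2) and (2.1), $|v^y-v'^y|\gtrapprox1$. Put
$$\omega=\frac{v^z-v'^z}{v^y-v'^y},\qquad\text{so that }|\omega|\lessapprox1 .$$
We claim that if $L_1>0$, then
$$H([\omega]_r\mid\ell)>0\qquad\text{for all } r>0.\tag{4.1}$$

Suppose instead that $\ell$ determines $[\omega]_r$ for some $r>0$. Then $\ell$ determines $\Gamma=[(\omega,v^z-\omega v^y)]_r$. This datum is the slope and intercept of a line in the velocity plane passing within $\lessapprox\delta^r$ of $v'$. We have $I(\Gamma:\ell'\mid X)=0$. By (H3), therefore,
$$H([\Gamma]_\rho\mid X,\ell')=H([\Gamma]_\rho\mid X)>0\qquad\text{for all }\rho>0.$$

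Let $\Gamma'$ be a copy of $\Gamma$ over $(X,\ell')$, independent of $\Gamma$, passing equally close to $v'$. By (2.1), $|\Gamma-\Gamma'|\gtrapprox1$. Both lines pass near $v'$, so their slopes differ by $\gtrapprox1$, and together they determine $[v']_r$. On the other hand,
$$H(\Gamma,\Gamma'\mid X,\ell')=2H(\Gamma\mid X)\ge H(\Gamma,\Gamma'\mid X),$$
so $I(\Gamma,\Gamma':\ell'\mid X)=0$. Hence $H([v']_r\mid X)=0$, contradicting (H2). This proves (4.1).

### Step 2. Freezing the directions

Fix $s'\in(0,s)$ and a small $\eta>0$. Constants in $O(\eta)$ depend only on $s-s'$. Put
$$\bar\tau=[\tau]_\eta,\qquad\bar\omega=[\omega]_\eta,\qquad F=(\bar\tau,\bar\omega,[v]_\eta).$$
Write $H_F$ and $I_F$ for quantities conditioned on $F$. Since $H(F)\le4\eta$, this conditioning costs little. We pay for it once, and then use the frozen directions in every block of scales shorter than $\eta$, as in Guth's proof of multilinear Kakeya [G].

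For any line $\lambda$ define
$$\lambda^1=\lambda^z-\bar\omega\lambda^y,\qquad\lambda^2=\lambda^y,$$
with velocities $v^1(\lambda)$ and $v^2(\lambda)$. Then
$$|v^1(\ell)-v^1(\ell')|\lessapprox\delta^\eta,\qquad|v^2(\ell)-v^2(\ell')|\gtrapprox1.\tag{4.2}$$
Since $L_1\le L_2$, the datum $X$ is equivalent, given $F$, to $(\tau,[\ell^1(\tau)]_{L_1},[\ell^2(\tau)]_{L_2})$.

For $c=(c^1,c^2)\in[0,\infty)^2$ put
$$V(\lambda;c)=\big([v^1(\lambda)]_{c^1},[v^2(\lambda)]_{c^2}\big),\qquad\mu(c)=H_F(V(\ell;c)\mid X),\qquad S(r)=H_F([\tau]_r\mid\ell).$$
The functions $\mu$ and $S$ are nondecreasing and $1$-Lipschitz in each variable.

### Step 3. A grid of scales

Take a large integer $N$, together with $g\in[0,\eta/4]$ and $h\in[\eta/8,\eta/4]$. Put $k=h/N$ and
$$c_{2j}=(g+h+jk,\ g+jk),\qquad c_{2j+1}=c_{2j}+(k,0)\qquad(j\ge0).$$
The *staircase* is the polygonal path through $c_0,c_1,\dots$. If $m=2j+i-1$ with $i\in\{1,2\}$, then $c_{m+1}=c_m+ke_i$. For such $m$, and for integers $x\ge0$, define
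$$B_i(j)=\inf_{0<r\le k}\frac{\mu(c_m+re_i)-\mu(c_m)}r,\qquad\sigma_0(x)=\inf_{0<r\le k}\frac{S(xk+r)-S(xk)}r,$$
and $\sigma(x)=\min\{\sigma_0(x),\sigma_0(x+1)\}$.

We claim that $N,g,h$ can be chosen so that, whenever $Jk\le L_2$,
$$k\sum_{j<J}\big(B_1(j)+B_2(j)\big)\ge bJk-O(\eta),\qquad k\sum_{x<J}\sigma(x)\ge sJk-O(\eta).\tag{4.3}$$

If $B_i(j)$ and $\sigma(x)$ are replaced by the difference quotients at $r=k$, the sums telescope to $\mu(c_{2J})$ and $S(Jk)$. These are at least $bJk-4\eta$ and $sJk-4\eta$, by (H2) and (H1).

To bound the error in this replacement, let $O_i(c)$ be the oscillation of $(\mu(c+re_i)-\mu(c))/r$ over $0<r\le\eta/N$. Define $O_0$ likewise for $S$. The error is at most $O_i(c_m)$ for $B_i(j)$, and at most $2O_0(xk)+O_0((x+1)k)$ for $\sigma(x)$. As $N\to\infty$, these bounded functions tend to $0$ almost everywhere, hence locally in $L^1$.

Choose $g,h$ independently and uniformly. Each $c_m$ then has a planar density $O(\eta^{-2})$, and each $xk$ with $x\ge N$ has a density $O(\eta^{-1})$. There are $O(N/\eta)$ terms, each of weight $k\le\eta/N$. So the expected total error tends to $0$, apart from the terms with $x<N$, which contribute at most $\eta$. This proves (4.3). Fix such $N,g,h$.

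### Step 4. Forgetting the point one block at a time

Put $p_m^i=\min\{c_m^i,L_i\}$ and
$$Z_m=\big(\tau,\ [\ell^1(\tau)]_{p_m^1},\ [\ell^2(\tau)]_{p_m^2}\big).$$
In Steps 4 and 5, "determines" and "copy" are conditional on $F$. For large $m$, $Z_m$ is equivalent to $X$. Call a line $\lambda$ *$m$-good* if:

**(a)** $H_F(f(\lambda,F))=H_F(f(\ell,F))$ for every expression $f$; $[v(\lambda)]_\eta=[v]_\eta$; and $|\lambda^i(\tau)-\ell^i(\tau)|\lessapprox\delta^{p_m^i}$ for $i=1,2$.

**(b)** $H_F([\tau]_{r'}\mid[\tau]_r,\lambda)\ge S(r')-S(r)$ for all $r\le r'$.

**(c)** $H_F(V(\lambda;c'')\mid V(\lambda;c'),Z_m)\ge\mu(c'')-\mu(c')$ for all points $c'\le c''$ of the staircase.

The line $\ell$ is $m$-good for every $m$. The next lemma resamples the line at each step. This prevents any dependence between the time and the line from being counted twice.

**Lemma 7.** *Let $\lambda$ be $(m+1)$-good and let $d\ge0$. Let $c$ be a vertex of the staircase or a point of $[0,\eta]^2$, with $p_m^i\le c^i+d$ for $i=1,2$. Put*
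$$U=\Big([\tau]_d,\ V(\lambda;c),\ [\lambda^1([\tau]_d)]_{p_m^1},\ [\lambda^2([\tau]_d)]_{p_m^2}\Big).$$
*Then there is an $m$-good line $\lambda^*$ with*
$$H_F(\lambda^*\mid Z_m)\ \ge\ H_F(\lambda\mid Z_{m+1})+I_F(Z_{m+1}:\lambda\mid U).$$

*Proof.* Let $\lambda^*$ be a copy of $\lambda$ over $U$, independent of $\tau$, which gives the same $U$ and the same $[v(\lambda)]_\eta$. Since $p_m^i\le c^i+d$, property (a) holds for $\lambda^*$. For the same reason, $(U,\tau)$ is equivalent to $(V(\lambda;c),Z_m)$.

For (b), the chain rule reduces us to the cases $r'\le d$ and $r\ge d$. In the first case the quantity is unchanged by copying. In the second, $U$ is determined by $([\tau]_r,\lambda^*)$ and also by $([\tau]_r,\lambda)$. Independence then gives
$$H_F([\tau]_{r'}\mid[\tau]_r,\lambda^*)=H_F([\tau]_{r'}\mid[\tau]_r,U)\ge H_F([\tau]_{r'}\mid[\tau]_r,\lambda).$$

For (c), split the staircase at $c$. Below $c$ the two lines have the same velocity digits, and we are conditioning on less. Above $c$, independence gives
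$$
\begin{aligned}
H_F(V(\lambda^*;c'')\mid V(\lambda^*;c'),Z_m)&=H_F(V(\lambda^*;c'')\mid V(\lambda^*;c'),U)\\
&=H_F(V(\lambda;c'')\mid V(\lambda;c'),U)\\
&\ge H_F(V(\lambda;c'')\mid V(\lambda;c'),Z_{m+1}).
\end{aligned}
$$
If $c\in[0,\eta]^2$, then $F$ determines $V(\lambda;c)$, and this computation applies to the whole staircase.

Finally, with $V=V(\lambda;c)$,
$$
\begin{aligned}
H_F(\lambda^*\mid Z_m)&=H_F(V\mid Z_m)+H_F(\lambda\mid U),\\
H_F(\lambda\mid Z_{m+1})&=H_F(V\mid Z_{m+1})+H_F(\lambda\mid U,Z_{m+1}).
\end{aligned}
$$
Subtracting gives the inequality. ∎

### Step 5. Three lower bounds for the gain

Call $I_F(Z_{m+1}:\lambda\mid U)$ the *gain*. Let $N_i$ be the number of $j\ge0$ with $c^i_{2j+i}\le L_i$. Thus $L_i-\eta\le N_ik\le L_i$. Fix $j<N_i$ and put $m=2j+i-1$. We use three choices of $(d,c)$. Each gives a bound that does not depend on the good line $\lambda$.

**(I) The planar theorem.** Suppose $j=j'+x$ with $B_i(j')>0$ and $\sigma_0(x)>0$. Take $d=xk$ and $c=c_{2j'+i-1}=c_m-(d,d)$. Conditionally on $U$, apply Lemma 4 to
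$$\tilde\tau=\frac{\tau-[\tau]_d}{\delta^{d}},\qquad\tilde v=\frac{v^i(\lambda)-[v^i(\lambda)]_{c^i}}{\delta^{c^i}},\qquad\tilde a=\frac{\lambda^i([\tau]_d)-[\lambda^i([\tau]_d)]_{c^i+d}}{\delta^{c^i+d}} .$$
Given $U$, the line $\lambda$ determines $(\tilde a,\tilde v)$, and $Z_{m+1}$ determines $[(\tilde\tau,\tilde a+\tilde\tau\tilde v)]_k$. Properties (b) and (c) give the two hypotheses of Lemma 4, with exponents $\sigma_0(x)$ and $B_i(j')$. So the gain is at least
$$k\min\{1,B_i(j')+\sigma_0(x)\}.$$

**(II) The second line, for $i=2$.** Take $d=g+jk$ and $c=(h+k,0)$. Put $\xi=[\lambda^2([\tau]_d)]_{d+k}$. This is determined by $(\lambda,U)$. It is also determined by $Z_{m+1}$, because $F$ gives $v(\lambda)$ to accuracy $\delta^\eta$. So the gain is at least $H_F(\xi\mid U)$.

The line $\ell'$ passes through $X$. By the first part of (4.2) and $p_m^1\le d+\eta$, the pair $(\ell',[\tau]_d)$ determines $U$. Also, up to an error $\lessapprox\delta^{d+k}$,
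$$\xi-\ell'^2([\tau]_d)=\big(v^2(\ell')-v^2(\lambda)\big)(\tau-[\tau]_d).$$
By the second part of (4.2), $(\xi,\ell',[\tau]_d)$ therefore determines $[\tau]_{d+k}$. So the gain is at least
$$H_F([\tau]_{d+k}\mid[\tau]_d,\ell').$$

**(III) The normal coordinate, for $i=1$.** Take $d=0$ and $c=c_m$, and put $\rho=c_m^1=g+(j+N)k$. The datum $[\lambda^1(\bar\tau)]_{\rho+k}$ is determined by $\lambda$ and also by $(Z_{m+1},U)$. Moreover, $[\lambda]_\rho$ determines $U$. By (a), the gain is at least
$$G_j:=H_F\big([\ell^1(\bar\tau)]_{\rho+k}\ \big|\ [\ell]_\rho\big).$$

Let $kA_i(j)$ be the largest of the bounds that apply, so $A_i(j)\in[0,1]$. Start with $\ell$ and a large $m$, and apply Lemma 7 repeatedly down to $m=0$, each time with the best choice of $(d,c)$. For steps with $j\ge N_i$, use only that the gain is nonnegative. The final line $\lambda$ satisfies $H_F(\lambda\mid Z_0)\le H_F(\ell)$. Hence
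$$I(X:\ell)+4\eta\ \ge\ I_F(X:\ell)\ \ge\ k\sum_{j<N_1}A_1(j)+k\sum_{j<N_2}A_2(j).\tag{4.4}$$

### Step 6. The initial scales

We claim that
$$k\sum_{j<J}A_i(j)\ge sJk-O(\eta)\qquad(i=1,2,\quad 0\le J\le N_i).\tag{4.5}$$

For $i=2$, the bounds (II) telescope, and (4.5) follows because $\ell'$ also satisfies (H1).

For $i=1$ we may assume $L_1>0$. The argument is a form of Wolff's hairbrush [W]. Without conditioning on $F$, take a copy $(\tau^\circ,\ell'^\circ)$ of $(\tau,\ell')$ over $\ell$, independent of $(\tau,\ell')$. Let $X^\circ,F^\circ,\bar\omega^\circ,V^\circ$ be the corresponding data. By (H1), (4.1) and (2.1),
$$|\bar\tau-\tau^\circ|\gtrapprox1,\qquad|\bar\omega-\bar\omega^\circ|\gtrapprox1 .$$

Write $V^\circ_m=V^\circ(\ell;c_m)$. Let $j<N_1$, $j'=j+N$ and $\rho=g+j'k$, so that $\rho+k\le L_1$. Consider the datum
$$W=(F,F^\circ,X^\circ,V^\circ_{2j'+1}).$$
It determines $[\ell]_\rho$. It also gives $\ell(\tau^\circ)$ and $v^z-\bar\omega^\circ v^y$ to accuracy $\delta^{\rho+k}$. Now
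$$\ell^1(\bar\tau)=\ell^1(\tau^\circ)+(\bar\tau-\tau^\circ)(v^z-\bar\omega^\circ v^y)+(\bar\tau-\tau^\circ)(\bar\omega^\circ-\bar\omega)\,v^y .$$
So $W$ and $[\ell^1(\bar\tau)]_{\rho+k}$ together determine $[v^y]_{\rho+k}$, and hence $V^\circ_{2j'+2}$. Therefore
$$G_j\ \ge\ H(V^\circ_{2j'+2}\mid W)\ \ge\ kB_2(j')-I\big(F:V^\circ_{2j'+2}\ \big|\ V^\circ_{2j'+1},X^\circ,F^\circ\big).$$
By the chain rule, the subtracted terms sum to at most $H(F)\le4\eta$. The shift from $j$ to $j'$ costs at most $Nk\le\eta$. Thus
$$k\sum_{j<J}A_1(j)\ge k\sum_{j<J}B_2(j)-O(\eta)\qquad(J\le N_1).\tag{4.6}$$

Suppose now that $B_1(j)=0$ for all $j<J$. Then (4.3) bounds the right side of (4.6) below by $bJk-O(\eta)$. Since $b\ge s$, this gives (4.5) for such $J$. For $i=1$, these are the only values of $J$ for which we use (4.5).

### Step 7. Summation

Choose $x_0\in[0,L_2/k]$ minimizing $\sum_{x<x_0}\sigma(x)-s'x_0$. By (4.3), $x_0k=O(\eta)$. By minimality,
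$$\sum_{x<J}\sigma(x_0+x)\ge s'J\qquad\text{whenever }(x_0+J)k\le L_2 .$$

We claim that for each $i$ there is an integer $P_i\in[0,N_i]$ with
$$k\sum_{j<N_i}A_i(j)\ \ge\ k\sum_{j<P_i}B_i(j)+s'P_ik+(L_i-P_ik)-O(\eta).\tag{4.7}$$

If $N_i\le x_0$, take $P_i=0$. Otherwise let $J\le N_i-x_0$ be largest such that $B_i(j)=0$ for all $j<J$. By Step 6, the indices $j<J$ contribute at least $s'Jk-O(\eta)$ to the left side of (4.7). If $J=N_i-x_0$, take $P_i=J$. If not, apply Lemma 5, with $s'$ in place of $s$, to
$$B(j)=B_i(J+j),\qquad A(j)=A_i(J+x_0+j),\qquad x\mapsto\sigma(x_0+x),$$
and $R=N_i-x_0-J$. Its hypothesis follows from (I), since $\sigma(x)$ is at most both $\sigma_0(x)$ and $\sigma_0(x+1)$. This gives (4.7) with $P_i=J+p$.

Put $P=\min\{P_1,P_2\}$. Adding the two cases of (4.7), and using (4.3) and (4.4), we get
$$I(X:\ell)\ \ge\ bPk+s'(L_1+L_2)+(1-s')\sum_{i=1}^2(L_i-P_ik)-O(\eta).$$
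The last sum is at least $L_1-Pk$, and $1-s'\ge b$. Hence
$$I(X:\ell)\ge s'(L_1+L_2)+bL_1-O(\eta).$$
Let $\eta\to0$ and then $s'\uparrow s$. This proves Proposition 6, and with it Theorem 1. ∎

## 5. Proof of Corollary 2

Fix $0<s'<s$ and $d>\dim_HE$. By countable subadditivity, there are $c>0$, a ball $Q$ of diameter $1$, and a set of directions of positive outer measure whose lines satisfy $\mathcal H^{s'}_\infty(E\cap Q\cap\ell)\ge c$. Translate $Q$ to the origin.

Cover $E\cap Q$ by dyadic cubes of side at most $2^{-n_0}$, with $\sum(\text{side})^d\le1$. Let $E_n$ be the union of the cubes of side $2^{-n}$. For some $n\ge n_0$, a set of directions of outer measure $\gtrsim n^{-2}$ has $\mathcal H^{s'}_\infty(E_n\cap Q\cap\ell)\gtrsim n^{-2}$.

Put $\delta=2^{-n}$ and choose $\gtrsim n^{-2}\delta^{-2}$ of these directions that are $\delta$-separated. A convex set $\Pi$ contains $\lesssim|\Pi|\delta^{-2}$ tubes with $\delta$-separated directions. So the resulting tubes satisfy the $1$-Frostman convex Wolff axiom with error $O(n^2)$.

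By the discrete Frostman lemma [FO, Appendix], each $E_n\cap Q\cap\ell$ contains a $(\delta,s',O(n^2))$-set. Apply Theorem 1 with $t=1$ and exponent $\min\{s',\frac12\}$. For large $n_0$ it gives
$$\delta^{-d}\gtrsim|E_n|_\delta\gtrsim n^{-2}\,\delta^{-1-\min\{s',1/2\}-s'+\varepsilon}.$$
Let $n_0\to\infty$, then $\varepsilon\to0$, $s'\uparrow s$ and $d\downarrow\dim_HE$. ∎
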